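\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{define}[theorem]{Definition}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ff}{\mathcal F}
\newcommand{\gen}{\mathcal S}
\newcommand{\Sh}{\mathrm{Sh}}

\begin{document}

\title{HYPERBOLIC EXTENSIONS of FREE GROUPS, CONVEX COCOMPACTNESS
and a CLOSING LEMMA for SUBGROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent
{\bf Abstract} $-$
Let $\Gamma$ be a finitely generated group of outer automorphisms of a free
group $F$, and suppose that the associated extension of $F$ is Gromov
hyperbolic. We prove that $\Gamma$ embeds quasi-isometrically in the free
factor graph if and only if its elements of infinite order are fully
irreducible. This supplies the converse to a theorem of Dowdall and Taylor.
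For an arbitrary hyperbolic extension, the orbit map becomes a
quasi-isometric embedding once finitely many quasiconvex stabilizers of free
factors are coned off. We also show that a finitely generated subgroup of $F$
is quasiconvex in the extension exactly when it has finite height, which
answers Swarup's question for these subgroups. The proofs rest on a closing
lemma modelled on the one in Fenley's characterization of quasigeodesic
pseudo-Anosov flows.
}

\section{Introduction}

This article compares two properties of a group of outer automorphisms of a
free group. One is the hyperbolicity of the extension it defines. The other
is the geometry of its orbits in the free factor graph. We show that periodic
free factors account for the whole difference between the two.

The model is the case of a closed surface $S$. Farb and Mosher \cite{FM}
introduced convex cocompact subgroups of the mapping class group, and proved
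that a subgroup with hyperbolic extension is convex cocompact.
Hamenst\"adt \cite{Ha} proved the converse. By \cite{Ha,KL} these are the
subgroups whose orbit map to the curve graph is a quasi-isometric embedding.

Now let $F$ be free of finite rank $r\geq 3$. A subgroup $\Gamma$ of
$\Out(F)$ has a preimage $E_\Gamma$ in $\Aut(F)$, and there is an exact
sequence
$$1\rightarrow F\rightarrow E_\Gamma\rightarrow\Gamma\rightarrow 1.$$
An outer automorphism is {\em atoroidal} if no positive power fixes a
nontrivial conjugacy class. It is {\em fully irreducible} if no positive power
fixes the conjugacy class of a proper free factor. Proper free factors are
always understood to be nontrivial. Their conjugacy classes are the vertices
of the {\em free factor graph} $\ff$, whose edges come from inclusions. This
graph is Gromov hyperbolic \cite{BF2} and takes the place of the curve graph.

\begin{define}
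A finitely generated subgroup of $\Out(F)$ is convex cocompact if its orbit
map to $\ff$ is a quasi-isometric embedding.
\end{define}

These groups were studied in \cite{HH,DT1}. When $\Gamma$ is infinite cyclic,
$E_\Gamma$ is hyperbolic exactly when a generator is atoroidal \cite{BF1,Br}.
Bestvina, Feighn and Handel \cite{BFH} gave examples with $\Gamma$ free.
Dowdall and Taylor \cite{DT1} then proved that $E_\Gamma$ is hyperbolic
whenever $\Gamma$ is convex cocompact and its infinite order elements are
atoroidal.

In contrast with surfaces, hyperbolicity of $E_\Gamma$ does not force convex
cocompactness. An atoroidal element may preserve a free factor, and there are
also non cyclic examples \cite{Uy}. This leaves the question of whether such
elements are the only obstruction. The difficulty is that a geodesic in
$\Gamma$ might stall in $\ff$ for long stretches without resembling any
periodic one. The closest earlier result is in \cite{DT2}. There a hyperbolic
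extension is shown to be convex cocompact if and only if the axes in
$E_\Gamma$ of all elements of proper free factors have projections to $\Gamma$
of uniformly bounded diameter. To our knowledge it has not been known whether
full irreducibility of the individual elements gives such a bound. We prove
that it does.

\vskip .1in
\noindent
{\bf Main theorem} $-$ For a finitely generated subgroup $\Gamma$ of
$\Out(F)$ the following are equivalent.

1) $E_\Gamma$ is hyperbolic, and every infinite order element of $\Gamma$ is
fully irreducible.

2) $\Gamma$ is convex cocompact, and every infinite order element of $\Gamma$
is atoroidal.

3) $E_\Gamma$ is hyperbolic, and every finitely generated subgroup of infinite
index in $F$ is quasiconvex in $E_\Gamma$.
\vskip .1in

The new implication is from 1) to 2). That 2) implies 3) is due to Dowdall and
Taylor \cite{DT1,DT2} and to Mj and Rafi \cite{MR}. We deduce the Main theorem
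from a statement with no irreducibility hypothesis. In any extension
$1\rightarrow F\rightarrow E\rightarrow Q\rightarrow 1$ the group $Q$ acts on
conjugacy classes of subgroups of $F$, and hence on $\ff$. To {\em cone off} a
subgroup of $Q$ is to add to the Cayley graph an edge between any two elements
of each left coset.

\vskip .1in
\noindent
{\bf Theorem A} $-$ Suppose that $E$ is hyperbolic. There are finitely many
proper free factors $A_1,\dots,A_l$, possibly none, whose conjugacy classes
have infinite quasiconvex stabilizers $Q_1,\dots,Q_l$ in $Q$, with the
following property. After $Q_1,\dots,Q_l$ are coned off, the orbit map
$Q\rightarrow\ff$ is a quasi-isometric embedding.
\vskip .1in

In rank three the comparison with surfaces becomes complete.

\vskip .1in
\noindent
{\bf Corollary B} $-$ Let $F$ have rank three and let $\Gamma\leq\Out(F)$ be
finitely generated. Then $E_\Gamma$ is hyperbolic if and only if $\Gamma$ is
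convex cocompact and its infinite order elements are atoroidal.
\vskip .1in

The same method decides which subgroups of the fiber are quasiconvex. A
subgroup $K$ of $E$ has {\em finite height} if there is a bound on the number
of distinct cosets $e_iK$ for which $\bigcap e_iKe_i^{-1}$ is infinite.
Quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS}.
Swarup asked whether the converse holds for finitely presented subgroups
\cite[Question 1.8]{Be}. Mitra \cite{Mi3} gave a positive answer for certain
edge groups of splittings.

\vskip .1in
\noindent
{\bf Theorem C} $-$ Suppose that $E$ is hyperbolic, and let $K$ be a finitely
generated subgroup of $F$. The following are equivalent.

1) $K$ is quasiconvex in $E$.

2) $K$ has finite height in $E$.

3) No nontrivial free factor of $K$ is normalized by an element of $E$ whose
image in $Q$ has infinite order.
\vskip .1in

Results of this type begin with Scott and Swarup \cite{SS}. For free fibers,
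quasiconvexity criteria were known when $Q$ is cyclic \cite{Mi2,Gh} or convex
cocompact \cite{DT2,MR}. In Theorem C the quotient is arbitrary.

\vskip .2in
\noindent
{\underline {Strategy of the proofs}}
\vskip .05in

The guiding idea comes from flows. Fenley \cite{Fe} proved that a
pseudo-Anosov flow in a closed hyperbolic $3$-manifold is quasigeodesic
precisely when its free homotopy classes of closed orbits have bounded size.
In his proof the possible failure is carried by chains of perfect fits, which
identify points of an ideal boundary. He shows that a perfect fit has bounded
thickness. When it is transported by the flow it must therefore recur, and it
then closes up to a periodic configuration. In this way a hypothesis about
closed orbits controls all orbits.

We follow the same plan, with geodesics of $Q$ in place of flow lines. Each
coset of $F$ is a tree. Four points of $\partial F$ determine a segment in
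each of these trees, and we call this family a {\em band}. A band that shrinks
along a geodesic of $Q$ plays the part of a perfect fit. Bounded thickness
becomes the following statement (Proposition \ref{closing}): if a subgroup
carries such a band, then a free factor of that subgroup has a core graph of
bounded size for as long as the band stays long. Only finitely many graphs
have bounded size, so the graph recurs, and this produces a periodic subgroup.
Height plays the part of the size of a free homotopy class. This gives
Theorem C.

For Theorem A, take two elements of one proper free factor which are shortest
at distant points of $Q$. Between these points their axes contain bands that
shrink in opposite directions, and such bands have no long subword in common.
A folding argument then puts one of the two bands inside a proper free factor
of bounded size, where the closing argument applies.

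Several tools are borrowed. The use of triples in $\partial F$ to lift $Q$ is
due to Mosher \cite{Mo}. Bands are a form of Mitra's ladders \cite{Mi1}.
Lemmas \ref{thin} and \ref{contract} are forms of the flaring property
\cite{BF1,MS}. Folds are due to Stallings \cite{St}. Dowdall and Taylor
\cite{DT2} also obtain their embedding from a coarse retraction onto $Q$.

\section{Background: Extensions as bundles of trees}

From now on $1\rightarrow F\rightarrow E\stackrel{p}{\rightarrow}Q\rightarrow1$
is exact and $E$ is hyperbolic. Then $Q$ is hyperbolic as well \cite{Mo}. We
use three standard facts about a hyperbolic group \cite{GH}. Quasigeodesics
stay close to geodesics. A finitely generated subgroup is quasiconvex if and
only if it is undistorted. Every infinite subgroup has an element of infinite
order.

Fix a basis $X$ of $F$ and a finite symmetric generating set $\gen$ of $E$
containing $X$. Let $d_E$ and $d_Q$ be the word metrics of $\gen$ and
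$p(\gen)$, so that $p$ is $1$-Lipschitz. A {\em geodesic} in $Q$ is a sequence
$q_0,\dots,q_n$ with $d_Q(q_i,q_j)=|i-j|$. For each geodesic we choose
$g_j\in\gen$ with $q_j=q_{j-1}p(g_j)$.

\vskip .05in
\noindent
{\bf The trees.} The coset $p^{-1}(q)$ is the vertex set of a tree $T_q$, in
which $x$ is joined to $x\xi$ by an edge labelled $\xi$, for $\xi\in X$. We
write $d$ for the metric of any of these trees and $|I|$ for the length of a
segment $I$. Segments always end at vertices. The group $F$ acts freely on
$T_q$ on the left, the quotient is a rose $R_q$, and this action identifies
$\partial T_q$ with $\partial F$. There is a nondecreasing integer valued
function $\eta$ such that
$$d_E(x,y)\ \leq\ d(x,y)\ \leq\ \eta(d_E(x,y))$$
for vertices $x,y$ of the same tree.

Right multiplication by $g\in\gen$ is an $F$-equivariant bijection from the
vertices of $T_q$ to those of $T_{qp(g)}$. It is $\Lambda$-bi-Lipschitz for a
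constant $\Lambda$ independent of $q$ and $g$. It extends by the identity on
$\partial F$, so we put $\alpha g=\alpha$ for $\alpha\in\partial F$. Let
$c_q(u,v,w)$ be the center of the tripod spanned by three vertices or ideal
points of $T_q$, the ideal ones being distinct. Quasi-isometries of trees
preserve centers up to bounded error. Hence there is a positive integer $C_0$
such that
\begin{equation}\label{centers}
d\big(c_q(u,v,w)\,g,\ c_{qp(g)}(ug,vg,wg)\big)\ \leq\ C_0 .
\end{equation}
Put $\kappa=2C_0+1$.

\vskip .05in
\noindent
{\bf Core graphs.} Let $P$ be a nontrivial finitely generated subgroup of $F$.
Its minimal subtree $T_q(P)$ in $T_q$ is the union of the lines with both ends
in $\partial P$. The {\em core graph} $Y_q(P)=P\backslash T_q(P)$ is finite,
has no vertex of valence one, and immerses in $R_q$. Let $|P|_q$ be its number
of edges. This depends only on the conjugacy class $[P]$ in $F$. Let $Q_P$ be
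the stabilizer of $[P]$ in $Q$, and define the {\em short set}
$$\Sh_s(P)\ =\ \{\,q\in Q\ :\ |P|_q\leq s\,\}.$$

\begin{lemma}\label{finite}
Fix $s$. Only finitely many classes $[P]$ satisfy $|P|_1\leq s$. Every
nonempty short set $\Sh_s(P)$ is a left translate of the short set of one of
these classes. Each $\Sh_s(P)$ lies in a bounded neighborhood of $Q_P$.
\end{lemma}

\begin{proof}
The labelled graph $Y_1(P)$ determines $[P]$, which gives the first claim.
Left multiplication by an element of $p^{-1}(q)$ maps $T_1$ isometrically to
$T_q$. It shows that $|P|_q=|q^{-1}[P]|_1$, and the second claim follows.
Finally $q^{-1}[P]$ takes finitely many values for $q$ in $\Sh_s(P)$. So this
set is a union of finitely many cosets $Q_Pq$.
\end{proof}

\begin{lemma}[pruning]\label{prune}
Let $U\subset T_q$ be a subtree invariant under $P\leq F$, and suppose that
$P\backslash U$ has at most $s$ edges. Let $J'\subset U$ be a segment with
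$|J'|>s$. Then one can remove at most $s$ from each end of $J'$ to obtain a
segment $J$ with the following property. For some nontrivial free factor $P'$
of $P$, with $|P'|_q\leq s$, the segment $J$ lies in $T_q(P')$ and maps onto
$Y_q(P')$.
\end{lemma}

\begin{proof}
The segment $J'$ projects to a reduced path in $P\backslash U$. This path is
longer than $s$, so its image is not a tree. The image therefore consists of a
nonempty subgraph $Z$ without vertices of valence one, with trees attached at
single points. A reduced path that leaves $Z$ cannot return to it. So the path
lies in $Z$, apart from embedded initial and final arcs of length at most $s$.
Let $J$ be the part of $J'$ over $Z$. Let $P'$ be the stabilizer in $P$ of the
component of the preimage of $Z$ that contains $J$. Then $Y_q(P')=Z$, and $P'$
is a free factor of $P$ because $Z$ is a subgraph.
\end{proof}

A {\em lift} of a geodesic $q_0,\dots,q_n$ is a sequence of vertices
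$u_j\in T_{q_j}$ with $d_E(u_{j-1},u_j)\leq\kappa$. Lifts satisfy
$|i-j|\leq d_E(u_i,u_j)\leq\kappa|i-j|$.

\begin{lemma}\label{thin}
There are an integer $M\geq1$ and an increasing integer valued function $N(B)$
with the following property. Suppose that two lifts of $q_0,\dots,q_n$ satisfy
$d(u_0,v_0)\leq B$ and $d(u_n,v_n)\leq B$. Then $d(u_j,v_j)\leq M$ whenever
$N(B)\leq j\leq n-N(B)$.
\end{lemma}

\begin{proof}
Choose a positive integer $\delta$ such that geodesic quadrilaterals in $E$
are $\delta$-slim, and such that every lift is within Hausdorff distance
$\delta$ of any geodesic with the same ends. Put $N(B)=B+2\delta+1$, and
consider a quadrilateral with corners $u_0,u_n,v_n,v_0$. For $j$ in the stated
range, $u_j$ is more than $2\delta$ away from the two short sides. Hence it is
within $3\delta$ of some $v_i$. Projecting to $Q$ gives $|i-j|\leq3\delta$, so
$d_E(u_j,v_j)\leq3\delta(\kappa+1)$. Take $M=\eta(3\delta(\kappa+1))$.
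\end{proof}

\section{Bands and their contraction}

\begin{define}[band]
A band is a quadruple $(\alpha,\beta,\gamma,\gamma')$ in $\partial F$ with
$\alpha\neq\beta$ and $\gamma,\gamma'\notin\{\alpha,\beta\}$. Its rung at $q$
is the segment
$$I(q)\ =\ [\,c_q(\alpha,\beta,\gamma),\ c_q(\alpha,\beta,\gamma')\,]$$
of the line from $\alpha$ to $\beta$ in $T_q$. Along a geodesic we write
$I_j=I(q_j)$.
\end{define}

Every vertex of this line is $c_q(\alpha,\beta,\gamma)$ for some $\gamma$.
By (\ref{centers}), the ends of the rungs form two lifts of any geodesic, and
\begin{equation}\label{growth}
|I(q')|\ \leq\ \Lambda|I(q)|+2C_0\qquad\text{when } d_Q(q,q')=1 .
\end{equation}
Moreover {\em every vertex of a rung $I_j$ lies on a lift that stays in the
rungs}. To see this, let $x$ be a vertex of $I(q)=[u,v]$ and let $g\in\gen$.
Then $x=c_q(u,v,x)$, so $xg$ is within $C_0$ of $[ug,vg]$. Hence $xg$ is
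within $2C_0$ of $I(qp(g))$. Repeating this in both directions along the
geodesic builds the lift.

The next lemma says that a band which is short at the end of a geodesic
contracts everywhere on the way there.

\begin{lemma}[contraction]\label{contract}
Let $B\geq2M$ be an integer. Put $N=N(B)$ and $C=M+2\eta((\kappa+1)N)$.
Suppose that a band has $|I_n|\leq B$ along a geodesic $q_0,\dots,q_n$, and
that $j+2N\leq n$. Let $f:T_{q_j}\rightarrow T_{q_{j+N}}$ be right
multiplication by $g_{j+1}\cdots g_{j+N}$, defined on vertices. Then:

i) $d(fx,fy)\leq\frac12d(x,y)+C$ for all vertices $x,y$ of $I_j$.

ii) $f$ sends each end of $I_j$ within $C$ of the corresponding end of
$I_{j+N}$.

iii) $f$ sends $T_{q_j}(P)$ within $C$ of $T_{q_{j+N}}(P)$, for every
nontrivial finitely generated $P\leq F$.
\end{lemma}

\begin{proof}
For any lift $(u_i)$ we have $d_E(fu_j,u_{j+N})\leq(\kappa+1)N$, and so
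\begin{equation}\label{liftclose}
d(fu_j,u_{j+N})\ \leq\ \eta((\kappa+1)N).
\end{equation}
This proves ii). It also proves iii), because each vertex of $T_{q_j}(P)$ has
the form $c_{q_j}(\alpha,\beta,\gamma)$ with $\alpha,\beta\in\partial P$.

For i), cut $[x,y]$ into at most $d(x,y)/B+1$ pieces of length at most $B$.
Through each subdivision point take a lift that stays in the rungs.
Consecutive lifts are within $B$ at $q_j$ and at $q_n$. By Lemma \ref{thin}
they are within $M$ at $q_{j+N}$. So the lifts through $x$ and $y$ are within
$\frac12d(x,y)+M$ at $q_{j+N}$. Now apply (\ref{liftclose}) to these two
lifts.
\end{proof}

For the rest of the article put
$$B_0\ =\ \max\{2M,\ \eta(2\kappa)\}.$$

\begin{lemma}[opposite directions]\label{opposite}
Along a geodesic $q_0,\dots,q_n$ let two bands have rungs $I_j$ and $I'_j$,
with $|I_0|\leq B_0$ and $|I'_n|\leq B_0$. If $N(B_0)\leq j\leq n-N(B_0)$,
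then $I_j$ meets every $F$-translate of $I'_j$ in length at most $M$.
\end{lemma}

\begin{proof}
Translating the second band by an element of $F$ does not change the lengths
of its rungs. So it is enough to consider vertices $x,y$ of $I_j\cap I'_j$.
Through each of them take a lift that stays in the first band from $q_j$ back
to $q_0$, and in the second band from $q_j$ on to $q_n$. The two lifts are
within $B_0$ at both ends. Lemma \ref{thin} gives $d(x,y)\leq M$.
\end{proof}

We will need two sources of shrinking bands. The first is distortion.

\begin{lemma}\label{distorted}
Let $K\leq F$ be finitely generated and not quasiconvex in $E$. For every $L$
there is a band with $I(1)\subset T_1(K)$, with $|I(1)|>L$, and with
$|I(q)|\leq B_0$ for some $q$ in $Q$.
\end{lemma}

\begin{proof}
Suppose that this fails for some $L$. Let $x,y$ be vertices of $T_1(K)$. They
lie on a line with ends $\alpha,\beta\in\partial K$. For each $z\in E$ choose
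$\gamma_z\in\partial F$ such that
$$c_{p(z)}(\alpha,\beta,\gamma_z)=c_{p(z)}(\alpha,\beta,z),
\qquad\text{and put}\qquad\bar z=c_1(\alpha,\beta,\gamma_z).$$
Then $\bar x=x$ and $\bar y=y$.

Let $z'=zg$ with $g\in\gen$, and consider the band
$(\alpha,\beta,\gamma_z,\gamma_{z'})$. By (\ref{centers}), both ends of its
rung at $p(z)$ are within $d_E$-distance $\kappa$ of
$c_{p(z')}(\alpha,\beta,z')$. So that rung has length at most
$\eta(2\kappa)\leq B_0$. The rung at $1$ is $[\bar z,\bar z']$, and it lies in
$T_1(K)$. Our assumption therefore gives $d(\bar z,\bar z')\leq L$.

Summing along a geodesic of $E$ yields $d(x,y)\leq L\,d_E(x,y)$. As $K$ acts
freely and cocompactly on $T_1(K)$, it is undistorted in $E$. This is a
contradiction.
\end{proof}

The second source is the axis of an element. For $a\in F-\{1\}$ let $\|a\|_q$
be the translation length of $a$ on $T_q$. It is a positive integer, so it
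attains its minimum over $Q$. A point where it does so is called a
{\em minimizer} for $a$.

\begin{lemma}\label{minimizer}
Let $\Theta\geq B_0$ be an integer and put $N_1=N(\Theta)$. Let
$q_0,\dots,q_n$ be a geodesic with $n\geq2N_1$, which starts at a minimizer
for $a$. Then some band on the axis of $a$ has $|I_0|=B_0$, and has
$|I_j|>\Theta$ for all $j$ with $2N_1\leq j\leq n$.
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be the fixed points of $a$, and let $t=\|a\|_{q_0}$. Cut a
fundamental domain for $a^{B_0}$ on the axis in $T_{q_0}$ into $t$ segments of
length $B_0$. Write the subdivision points as
$c_{q_0}(\alpha,\beta,\gamma_i)$, $0\leq i\leq t$, with
$\gamma_t=a^{B_0}\gamma_0$.

At any $q$, the rungs of the $t$ bands $(\alpha,\beta,\gamma_{i-1},\gamma_i)$
form a path from a vertex to its image under $a^{B_0}$. Their total length is
thus at least $B_0\|a\|_q\geq B_0t$. In particular one of these bands has
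$|I_{N_1}|\geq B_0>M$.

Suppose that this band had $|I_j|\leq\Theta$ for some $j\geq2N_1$. Then Lemma
\ref{thin}, applied to the ends of its rungs over $q_0,\dots,q_j$, would give
$|I_{N_1}|\leq M$. So no such $j$ exists.
\end{proof}

\section{Bounds on core graphs and the closing lemma}

We now transfer contraction from a band to a subgroup that carries it. The
point is that the rank of a subgroup is the same in every tree $T_q$. The
additive error in Lemma \ref{contract} is therefore paid only a bounded number
of times.

\begin{lemma}\label{size}
Keep the hypotheses and notation of Lemma \ref{contract}. Let $P\leq F$ be
nontrivial of rank at most $k$. Suppose that a segment $J\subset I_j$ lies in
$T_{q_j}(P)$ and maps onto $Y_{q_j}(P)$. Then
$$|P|_{q_{j+N}}\ \leq\ \tfrac12|P|_{q_j}+3kC .$$
\end{lemma}

\begin{proof}
Cut $Y_{q_j}(P)$ at its vertices of valence at least three and at the images
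of the ends of $J$. This leaves at most $3k$ arcs. The image of $J$ is a
reduced path which covers the graph, and it begins and ends at cut points. So
it crosses each arc completely. Each arc therefore has a lift contained in
$I_j$.

Define a $P$-equivariant map from $T_{q_j}(P)$ to $T_{q_{j+N}}$ as follows. It
agrees with $f$ on the lifts of the cut points, and it sends lifts of arcs to
geodesics. By Lemma \ref{contract} i) and equivariance, an arc of length $h$
goes to a segment of length at most $\frac12h+C$. The image of the map is a
$P$-invariant subtree, so it contains $T_{q_{j+N}}(P)$. Adding the lengths
over the arcs gives the inequality.
\end{proof}

The following is our counterpart of the bounded thickness of perfect fits.
Together with Lemma \ref{finite} it acts as a closing lemma. From here on
$N_0$ and $C$ denote the constants $N$ and $C$ of Lemma \ref{contract} for
$B=B_0$, unless we say otherwise.

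\begin{proposition}\label{closing}
Given positive integers $k$ and $s_0$, there are integers $s$ and
$\Theta\geq\max\{B_0,s_0\}$ with the following property. Let $q_0,\dots,q_n$
be a geodesic, and consider a band with
$$|I_n|\leq B_0\qquad\text{and}\qquad|I_j|>\Theta\ \text{ for }\ 0\leq j\leq m.$$
Let $K\leq F$ be nontrivial of rank at most $k$. Suppose that
$|K|_{q_0}\leq s_0$, and that both ends of $I_0$ are within $s_0$ of
$T_{q_0}(K)$. Then there are nontrivial subgroups
$K\geq P_0\geq P_1\geq\cdots$, each a free factor of the preceding one, such
that
$$q_{iN_0}\in\Sh_s(P_i)\qquad\text{whenever } iN_0\leq m .$$
At most $k$ of the $P_i$ are distinct.
\end{proposition}

\begin{proof}
Put $s=\max\{s_0,6kC\}$ and $w=6C+2s$. Choose $\Theta\geq\max\{B_0,2w+s\}$.
By (\ref{growth}) we can take $\Theta$ so large that $|I(q)|\leq B_0$ and
$d_Q(q,q')\leq2N_0$ imply $|I(q')|\leq\Theta$. Then $m+2N_0<n$, so Lemma
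\ref{contract} applies at every $j\leq m$.

We use one elementary fact about trees. If both ends of a segment of length
greater than $2h$ are within $h$ of a subtree, then removing at most $h$ from
each end leaves a segment inside the subtree.

We construct $P_i$ by induction, together with a segment $J_i$, so that the
following holds at $q=q_{iN_0}$:
\begin{quote}
$(*)$ \ $|P_i|_q\leq s$. The segment $J_i$ is obtained from $I_{iN_0}$ by
removing at most $w$ from each end. It lies in $T_q(P_i)$ and maps onto
$Y_q(P_i)$.
\end{quote}

\noindent
{\bf Step 1} $-$ The initial subgroup.

Removing at most $s_0$ from each end of $I_0$ leaves a segment of $T_{q_0}(K)$
which is longer than $s$. Lemma \ref{prune} provides $P_0$ and $J_0$. The
total amount removed from each end is at most $s_0+s\leq w$.

\vskip .05in
\noindent
{\bf Step 2} $-$ The induction.

Suppose that $(*)$ holds for $i$, and that $(i+1)N_0\leq m$. Let
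$q'=q_{(i+1)N_0}$. Lemma \ref{size} gives
$$|P_i|_{q'}\ \leq\ \tfrac12s+3kC\ \leq\ s .$$
Now use the three parts of Lemma \ref{contract}. An end of $I(q')$ is within
$C$ of the image under $f$ of an end of $I_{iN_0}$. That image is within
$\frac12w+C$ of the image of an end of $J_i$. The latter is within $C$ of
$T_{q'}(P_i)$. So both ends of $I(q')$ are within
$$\tfrac12w+3C\ =\ w-s$$
of $T_{q'}(P_i)$. Removing at most $w-s$ from each end of $I(q')$ leaves a
segment of this subtree which is longer than $s$. Lemma \ref{prune} removes at
most $s$ more from each end, and provides $P_{i+1}$ and $J_{i+1}$ satisfying
$(*)$.

\vskip .05in
Finally, a free factor of $P_i$ of the same rank as $P_i$ is equal to $P_i$.
So the sequence takes at most $k$ values.
\end{proof}

Lemma \ref{size} also controls the stabilizers.

\begin{proposition}\label{stabilizer}
For every nontrivial finitely generated $P\leq F$, the subgroup $Q_P$ is
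quasiconvex in $Q$.
\end{proposition}

\begin{proof}
Let $k$ be the rank of $P$. Choose a nontrivial $a\in P$ that lies in no
proper free factor of $P$, for instance the product of the squares of a basis.
Let $\alpha,\beta$ be its fixed points, and consider a band
$(\alpha,\beta,\gamma,a\gamma)$. Each rung $I(q)$ is a fundamental domain for
the axis of $a$. It maps onto $Y_q(P)$, since otherwise $a$ would lie in a
proper free factor of $P$.

Let $N,C$ be the constants of Lemma \ref{contract} for
$B=\max\{2M,|I(1)|\}$, and put $s=\max\{|P|_1,6kC\}$. Take a geodesic from a
point $q_0\in Q_P$ to $q_n=1$. We have $|P|_{q_0}=|P|_1\leq s$. By induction
and Lemma \ref{size}, $|P|_{q_{iN}}\leq s$ whenever $(i+1)N\leq n$. So the
geodesic stays within $2N$ of $\Sh_s(P)$. By Lemma \ref{finite} it stays in a
neighborhood of $Q_P$ whose radius does not depend on $q_0$. Translating by
elements of $Q_P$ gives the same bound for any geodesic with ends in $Q_P$.
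\end{proof}

\section{Quasiconvexity and height}

\begin{proof}[Proof of Theorem C]
That 1) implies 2) is the theorem of \cite{GMRS}.

Suppose that 3) fails, so that a nontrivial $P\leq K$ is normalized by an
element $e$ with $p(e)$ of infinite order. The cosets $e^iK$ are all distinct,
and $P$ lies in every $e^iKe^{-i}$. So $K$ has infinite height, and 2) implies
3).

It remains to show that 3) implies 1). Suppose that $K$ is not quasiconvex.
Let $k$ be its rank and put $s_0=|K|_1$. Take $s$ and $\Theta$ from
Proposition \ref{closing}. By Lemma \ref{finite} there is a number $D$ such
that $\Sh_s(P)$ has diameter at most $D$ whenever $Q_P$ is finite. Fix an
integer $m$ with $m/k-N_0>D$.

By (\ref{growth}) there is $L$ such that $|I(1)|>L$ forces $|I(q)|>\Theta$
whenever $d_Q(1,q)\leq m$. Lemma \ref{distorted} gives a band with
$I(1)\subset T_1(K)$ and $|I(1)|>L$, together with a point at which its rung
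has length at most $B_0$. Apply Proposition \ref{closing} along a geodesic
from $1$ to this point.

There are at least $m/N_0$ indices $i$, and the $P_i$ take at most $k$ values.
So one nontrivial free factor $P$ of $K$ occurs for at least $m/(kN_0)$
indices. Then $\Sh_s(P)$ has diameter at least $m/k-N_0>D$, and hence $Q_P$ is
infinite. Since $Q$ is hyperbolic, $Q_P$ has an element of infinite order. Any
preimage in $E$ conjugates $P$ to an $F$-conjugate of $P$, so some preimage
normalizes $P$. Thus 3) fails.
\end{proof}

\section{Folding and the free factor graph}

Proposition \ref{closing} needs a subgroup of bounded size to start from. The
free factors of $F$ have core graphs of every size, and the next lemma closes
this gap. It does not use hyperbolicity. A {\em natural edge} of a graph is a
maximal path whose interior vertices have valence two. A finite connected
graph of rank $r\geq2$ with no vertex of valence one has at most $3r-3$
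natural edges.

\begin{lemma}\label{fold}
There is an integer $s_0$, depending only on $r$ and $M$, with the following
property. Let $a,b$ be nontrivial elements of one proper free factor of $F$.
Let $I$ and $I'$ be segments longer than $s_0$ in their axes in $T_q$. Suppose
that $I$ meets every $F$-translate of $I'$ in length at most $M$. Then there
is a proper free factor $A$ with $|A|_q\leq s_0$, such that one of the
segments $I,I'$ has both ends within $s_0$ of $T_q(A)$.
\end{lemma}

\begin{proof}
Put $t=(3r-3)(M+1)+1$ and $s_0=3t$. Let $A_0$ be a proper free factor
containing $a$ and $b$, and let $Y=Y_q(A_0)$. If $Y$ has at most $t$ edges,
take $A=A_0$. Assume from now on that it has more.

\vskip .05in
\noindent
{\bf Step 1} $-$ A graph of intermediate size.

Attach loops to $Y$ at one vertex, spelling a basis of a complementary free
factor. This gives a graph of rank $r$ with no vertex of valence one. It has a
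label preserving map to $R_q$, which is a homotopy equivalence.

If such a map is not an immersion, fold two edges that have the same label and
the same initial vertex $v$. Their terminal vertices are distinct, because the
map is injective on $\pi_1$. So the fold is a homotopy equivalence. Only $v$
can acquire valence one. In that case the vertex at the other end of the
folded edge has valence at least three, and we delete $v$ together with that
edge. The new graph has the same properties as the old one, and has one or two
edges fewer.

This process ends at $R_q$, which has $r<t$ edges. So at some stage we have a
graph $G$ with $t-1$ or $t$ edges. It has a natural edge $\varepsilon$ of
length at least $M+1$.

\vskip .05in
\noindent
{\bf Step 2} $-$ One of the segments avoids $\varepsilon$.

The axes of $a$ and $b$ project to paths in $Y$ whose images in $R_q$ are
reduced. Hence their images at every stage are reduced, and they never use a
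deleted edge. In particular $I$ and $I'$ define reduced paths in $G$.

If both paths crossed all of $\varepsilon$, in either direction, then $I$
would share a segment of length $M+1$ with a translate of $I'$. So one of
them, say $I$, does not. It can then meet the interior of $\varepsilon$ only
in an initial arc and a final arc. Removing at most $t$ from each end of $I$
leaves a segment $J'$, longer than $t$, whose path lies in a component $Z$ of
the complement of the interior of $\varepsilon$.

\vskip .05in
\noindent
{\bf Step 3} $-$ The free factor.

The graph $G$ has no vertex of valence one, so $Z$ has rank less than $r$.
Since $Z$ is a subgraph of $G$, its fundamental group is a free factor of $F$
different from $F$. Fold $Z$ until it immerses in $R_q$. The result has at
most $t$ edges and still carries the path of $J'$. Its universal cover
therefore embeds in $T_q$ as a subtree containing $J'$, invariant under a
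conjugate of $\pi_1(Z)$.

Lemma \ref{prune} now gives a nontrivial free factor $A$ of this conjugate
with $|A|_q\leq t$, such that the ends of $J'$ are within $t$ of $T_q(A)$. The
ends of $I$ are within $2t$ of $T_q(A)$.
\end{proof}

Fix $s_0$ from Lemma \ref{fold}. Fix $s$ and $\Theta$ from Proposition
\ref{closing}, applied with $k=r$ and this $s_0$. Consider the classes of
proper free factors $A$ for which $|A|_1\leq s$ and $Q_A$ is infinite. There
are finitely many of them. Let $A_1,\dots,A_l$ represent them, and put
$Q_i=Q_{A_i}$. Let $\hat d$ be the metric on $Q$ obtained by coning off
$Q_1,\dots,Q_l$. It is left invariant, and $\hat d\leq d_Q$.

By Lemma \ref{finite} there is $D_0$ such that
\begin{equation}\label{shortbounded}
\Sh_s(P)\ \text{ has $\hat d$-diameter at most } D_0,\
\text{ for every proper free factor } P .
\end{equation}
Indeed, up to left translation there are finitely many such sets. Each of them
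lies in a bounded neighborhood of a finite group or of some $Q_i$.

\begin{proposition}\label{key}
There is $D$ with the following property. If $a,b$ are nontrivial elements of
one proper free factor of $F$, then any minimizer for $a$ is within
$\hat d$-distance $D$ of any minimizer for $b$.
\end{proposition}

\begin{proof}
Let $q_0,\dots,q_n$ be a geodesic from a minimizer for $a$ to a minimizer for
$b$. Put
$$N_1=N(\Theta)\qquad\text{and}\qquad D_1=r(D_0+N_0)+2N_1 .$$
We will show that $D=2D_1+1$ works. We may assume that $n\geq4N_1$.

By Lemma \ref{minimizer} there is a band on the axis of $a$ with $|I_0|=B_0$,
and with $|I_j|>\Theta$ for $j\geq2N_1$. The same lemma, applied from the
other end, gives a band on the axis of $b$ with $|I'_n|=B_0$, and with
$|I'_j|>\Theta$ for $j\leq n-2N_1$.

\vskip .05in
\noindent
{\bf Claim} $-$ Every $q_j$ is within $\hat d$-distance $D_1$ of $q_0$ or of
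$q_n$.
\vskip .05in

This is clear unless $2N_1\leq j\leq n-2N_1$. For such a $j$, Lemma
\ref{opposite} shows that $I_j$ and $I'_j$ satisfy the hypotheses of Lemma
\ref{fold}. Let $A$ be the resulting proper free factor. There are two cases.

\vskip .05in
\noindent
{\underline {Case 1}} $-$ The ends of $I_j$ are within $s_0$ of $T_{q_j}(A)$.

Apply Proposition \ref{closing} to $K=A$, to the first band, and to the
geodesic $q_j,q_{j-1},\dots,q_0$, with $m=j-2N_1$. The subgroups $P_i$ that it
produces are proper free factors of $F$, and fewer than $r$ of them are
distinct. We have $q_{j-iN_0}\in\Sh_s(P_i)$ whenever $iN_0\leq m$.

By (\ref{shortbounded}), each run of indices with the same subgroup
contributes at most $D_0$ to the distance $\hat d$. Each passage from one run
to the next contributes at most $N_0$. The last of these points is within
$N_0+2N_1$ of $q_0$. Hence $\hat d(q_j,q_0)\leq D_1$.

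\vskip .05in
\noindent
{\underline {Case 2}} $-$ The ends of $I'_j$ are within $s_0$ of $T_{q_j}(A)$.

The same argument, with the second band and the geodesic $q_j,\dots,q_n$,
gives $\hat d(q_j,q_n)\leq D_1$. This proves the Claim.

\vskip .05in
Let $j$ be the largest index with $\hat d(q_0,q_j)\leq D_1$. Either $j=n$, or
else $\hat d(q_{j+1},q_n)\leq D_1$ by the Claim. In both cases
$\hat d(q_0,q_n)\leq2D_1+1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The groups $Q_i$ are infinite by their choice, and they are quasiconvex by
Proposition \ref{stabilizer}. Fix a vertex $o$ of $\ff$, which is a connected
graph. The orbit of $o$ under a coset $qQ_i$ lies within $d_\ff(o,[A_i])$ of
the vertex $q[A_i]$. So the orbit map $q\mapsto qo$ is Lipschitz for the
metric $\hat d$.

For each vertex $[A]$ of $\ff$, choose a nontrivial element of $A$ and a
minimizer $\rho([A])$ for it. The set of minimizers of an element depends only
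on its conjugacy class in $F$. Adjacent vertices of $\ff$ have representatives
that lie in one proper free factor. So Proposition \ref{key} shows that $\rho$
is $D$-Lipschitz from $\ff$ to $(Q,\hat d)$.

If $e\in E$, then left multiplication by $p(e)$ takes minimizers for $a$ to
minimizers for $eae^{-1}$. Proposition \ref{key} therefore also gives
$\hat d(\rho(qo),q\rho(o))\leq D$ for all $q$ in $Q$. It follows that
$$\hat d(q,q')\ \leq\ D\,d_\ff(qo,q'o)+2D+2\,d_Q(1,\rho(o))$$
for all $q,q'$ in $Q$. Hence the orbit map is a quasi-isometric embedding.
\end{proof}

\section{Convex cocompact subgroups}

\begin{proof}[Proof of the Main theorem]
Assume 1). Suppose that an infinite order element of $\Gamma$ is not
atoroidal. Then a positive power of it has a representative in $E_\Gamma$ that
commutes with a nontrivial element of $F$. These two elements generate
$\mathbb Z^2$, which is impossible in a hyperbolic group.

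Next apply Theorem A with $Q=\Gamma$. Each $Q_i$ is an infinite subgroup of a
hyperbolic group, so it contains an element of infinite order. This element
fixes $[A_i]$, contrary to 1). Hence $l=0$, nothing is coned off, and $\Gamma$
is convex cocompact. This proves 2).

Assume 2). Then $E_\Gamma$ is hyperbolic by the main theorem of \cite{DT1}.
Under the same hypothesis it is proved in \cite{DT2}, and also in \cite{MR},
that finitely generated subgroups of infinite index in $F$ are quasiconvex in
$E_\Gamma$. This is 3).

Assume 3). Suppose that an infinite order element of $\Gamma$ has a positive
power fixing the class of a proper free factor $A$. Some representative of
this power normalizes $A$. By Theorem C the subgroup $A$ is not quasiconvex,
although it is finitely generated and has infinite index in $F$. This
contradiction proves 1).
\end{proof}

\begin{proof}[Proof of Corollary B]
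In rank three a proper free factor has rank one or two. An automorphism of a
free group of rank one preserves a generator up to inversion. An automorphism
of a free group of rank two preserves the conjugacy class of the commutator of
a basis up to inversion, by a theorem of Nielsen. So every atoroidal element
of $\Out(F)$ is fully irreducible.

If $E_\Gamma$ is hyperbolic, then the infinite order elements of $\Gamma$ are
atoroidal, as shown above. Thus hyperbolicity of $E_\Gamma$ is equivalent to
condition 1) of the Main theorem.
\end{proof}

\section{Concluding remarks}

\noindent
{\bf Extensions with reducible elements}

Theorem A is a necessary condition for hyperbolicity in every rank. We do not
prove a converse when $l>0$. Such a converse would need hypotheses on the
extensions of $F$ by the groups $Q_i$, since coning off discards all
information about them. It would be interesting to know whether these
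hypotheses can be arranged into a characterization by induction on the rank.

\vskip .1in
\noindent
{\bf Swarup's question in general}

Theorem C concerns subgroups of the fiber only, and it leaves the general
question open. Normality of $F$ is essential to Lemma \ref{size}. It lets one
and the same subgroup act on every tree $T_q$, which bounds the number of arcs
in its core graph. If $F$ were only commensurated, one would have to pass to
subgroups of larger and larger index, and this bound would be lost.

\end{document}
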